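\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\st}{\mathbf{s}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Second-class particles in rarefaction fans]{The scaling limit of second-class particles in rarefaction fans of the stochastic six-vertex model and ASEP}
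\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic six-vertex model, ASEP, second-class particle, directed landscape.}

\begin{document}

\begin{abstract}
We determine the fluctuations of a second-class particle in a rarefaction fan of the stochastic six-vertex model and of ASEP. For any initial condition whose density drops across the origin, a particle that travels in the interior of the fan has an almost sure speed $U$, and $N^{-2/3}(X(Nt)-UNt)$ converges, up to an explicit factor, to a universal process built from the directed landscape. This process is independent of $U$ and does not depend on the model or on the initial condition. The best previous bound on these fluctuations was $t^{7/9+\delta}$, for step initial conditions. We also find the joint scaling limit of all trajectories of the multi-class process.
\end{abstract}

\maketitle

\section{Introduction}
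\subsection{Preface}
The stochastic six-vertex model \cite{GS92} and its continuous-time degeneration, the asymmetric simple exclusion process (ASEP), are two basic conservative systems in the Kardar--Parisi--Zhang (KPZ) class. A second-class particle marks the site where two coupled copies of such a system differ. It is the microscopic counterpart of a characteristic of the hydrodynamic equation. When the initial density drops across the origin, a whole fan of characteristics starts there, and the particle chooses one of them at random.

This choice is well understood. For the totally asymmetric process (TASEP), the speed $X(t)/t$ converges in law by \cite{FK95} and almost surely by \cite{MG05,FP05}, and general initial conditions are treated in \cite{CP13}. For ASEP, convergence in law was proved in \cite{FGM09} and recently, for general initial conditions, in \cite{BD26}. Almost sure convergence from step initial conditions is due to Aggarwal, Corwin and Ghosal \cite{ACG23} for ASEP, and to Drillick and Haunschmid-Sibitz \cite{DH24} for the stochastic six-vertex model.

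Much less is known about how the particle fluctuates around the characteristic it has chosen. It is shown in \cite{DH24} that $X(t)-Ut=o(t^{7/9+\delta})$, where $U$ is the random speed. That paper points to $2/3$, the exponent at stationarity \cite{BS10,LS23}, as the best one could hope for, and notes that the exact fluctuations are unknown for both models. Better control of higher-class particles was also the motivation for the censoring inequality of \cite{DH26}.

In this paper we find the exponent and the full scaling limit. Our main result, Theorem~\ref{thm:main}, is a functional limit theorem for $X(t)-Ut$ on the scale $t^{2/3}$, for all parameters and for arbitrary initial conditions that produce a fan. To our knowledge it is new even for TASEP. The limit process comes from Theorem~\ref{thm:all}, which describes all trajectories of the multi-class process at once.

\subsection{The model}
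Particles have classes in $\Z\cup\{\pm\infty\}$, and a smaller class means a higher priority.

For the \emph{stochastic six-vertex model}, fix $0<b_1<b_2<1$ and put $q=b_1/b_2$ and $\kappa=(1-b_1)/(1-b_2)$. Each vertex of $\Z\times\Z_{\ge0}$ carries two independent coins, with success probabilities $b_1$ and $b_2$. Two paths enter the vertex, one from the left and one from below. If the left one has the higher priority, they cross exactly when the $b_2$-coin succeeds. If the other one has, they cross exactly when the $b_1$-coin succeeds. Otherwise both turn. The state at time $t$ consists of the classes entering row $t$ from below. Vertices where both coins fail cut each row into finite pieces, so the process is defined for every initial condition \cite{Agg20}. We do not apply the shift by $t$ used in \cite{DH26}, which has no effect on $X(t)-Ut$.

For \emph{ASEP}, fix $q\in[0,1)$. Each bond of $\Z$ carries Poisson clocks of rates $1$ and $q$. The first exchanges the two particles if the left one has the higher priority, and the second exchanges them if the right one has.

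Everything below applies to both models. We observe them at integer times and interpolate trajectories linearly. All initial conditions are run with the same coins or clocks, and $\cF_t$ is the $\sigma$-algebra these generate up to time $t$. A configuration $\eta\in\{0,1\}^\Z$ of particles and holes evolves to $\eta_t$. We use two standard properties of this coupling.
\begin{enumerate}[label=(P\arabic*)]
\item If $\zeta\le\eta$, then $\zeta_t\le\eta_t$, and the number of discrepancies is conserved. Nested configurations form a multi-class process, and adjacent classes may be merged. A single discrepancy is called a \emph{second-class particle}.
\item The value $\eta_t(y)$ depends only on the values of $\eta$ in a finite window determined by the coins or clocks. A second-class particle $Y$ satisfies $\Pb(|Y(t+1)-Y(t)|>k\mid\cF_t)\le Ce^{-ck}$.
\end{enumerate}

The flux at density $\rho$ is the strictly concave function
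\[
j(\rho)=\frac{\kappa\rho}{1+(\kappa-1)\rho}\quad\text{(six-vertex model)},\qquad j(\rho)=(1-q)\rho(1-\rho)\quad\text{(ASEP)}.
\]
Let $\cV=(j'(1),j'(0))$ and let $\varrho\colon\cV\to(0,1)$ be the inverse of $j'$. For $v\in\cV$ and $\rho=\varrho(v)$, set
\begin{equation}\label{eq:constants}
\beta(v)=\big(2\rho(1-\rho)j''(\rho)^2\big)^{1/3},\qquad \sigma(v)=\big(\tfrac12\rho^2(1-\rho)^2|j''(\rho)|\big)^{1/3}.
\end{equation}

\begin{definition}[Packed process]
The packed process starts with a particle of class $i$ at each site $i\in\Z$. We write $X_i(t)$ for the position of this particle. The classes $i\le x$ together form the process started from the step $\st_x=\one_{(-\infty,x]}$.
\end{definition}

\begin{proposition}[\cite{ACG23,DH24}]\label{prop:speed}
The speeds $U_i=\lim_{t\to\infty}X_i(t)/t\in\cV$ exist almost surely, and $\varrho(U_i)$ is uniform on $(0,1)$.
\end{proposition}

\subsection{Main theorem}
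Let $\cW$ be the separable Banach space of continuous paths $\gamma\colon[0,\infty)\to\R$ that have a slope $u(\gamma)=\lim_{t\to\infty}\gamma(t)/t$, with norm $\|\gamma\|=\sup_t|\gamma(t)|/(1+t)$. Convergence in $\cW$ implies locally uniform convergence. For a trajectory $Y$ with speed $U\in\cV$, define $\xi^Y_N\in\cW$ by
\[
\xi_N^Y(t)=\frac{Y(Nt)-Y(0)-UNt}{\beta(U)N^{2/3}}.
\]
We say that $\eta$ has \emph{densities} $\rho_-,\rho_+$ if $n^{-1}\sum_{x=1}^n\eta(\pm x)\to\rho_\pm$, and we then write $v_\pm=j'(\rho_\pm)$.

\begin{theorem}\label{thm:main}
Let $\eta$ be any configuration with $\eta(0)=0$ and densities $\rho_->\rho_+$, and let $X$ be a second-class particle added at the origin. Let $\mathsf I$ be the event that $X(t)/t$ has a limit point in the open fan $(v_-,v_+)$.
\begin{enumerate}[label=(\roman*)]
\item We have $\Pb(\mathsf I)=1$ whenever
\begin{equation}\label{eq:mild}
\liminf_{n\to\infty}\frac1{\sqrt n}\sum_{x=1}^n(\eta(-x)-\rho_-)<\infty\quad\text{and}\quad\liminf_{n\to\infty}\frac1{\sqrt n}\sum_{x=1}^n(\rho_+-\eta(x))<\infty.
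\end{equation}
\item Almost surely on $\mathsf I$, the speed $U=\lim X(t)/t$ exists, and there is a random $C<\infty$ such that $|X(t)-Ut|\le t^{2/3}(\log\log t)^C$ for all large $t$.
\item Conditioned on any event $\mathsf E\subset\mathsf I$ of positive probability, $\xi_N^X$ converges in law in $\cW$ to the process $\xi$ of Theorem~\ref{thm:all} below.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:mild} holds for step initial conditions, for data that are periodic on each side, and almost surely for two-sided Bernoulli data. In these cases (iii) gives
\[
\Big(U,\ \frac{X(N\,\cdot)-UN\,\cdot}{N^{2/3}}\Big)\Longrightarrow\big(U,\ \beta(U)\,\xi\big),\qquad\text{with $\xi$ independent of $U$}.
\]

To define $\xi$, let $\cL(x,s;y,t)$ be the directed landscape of \cite{DOV22}. For $t>0$, the formula
\[
m_t\big((x,x']\times(y,y']\big)=\cL(x,0;y,t)+\cL(x',0;y',t)-\cL(x,0;y',t)-\cL(x',0;y,t)
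\]
defines a random measure on $\R^2$, whose support was studied in \cite{BGH22}. Fix $\alpha\in\cV$ and rescale all trajectories of the packed process around the direction $\alpha$:
\begin{equation}\label{eq:muN}
\gamma_i(t)=\frac{X_i(Nt)-\alpha Nt}{\beta(\alpha)N^{2/3}},\qquad \mu_N=\frac1{\sigma(\alpha)N^{1/3}}\sum_{i\in\Z}\delta_{\gamma_i}.
\end{equation}
Measures on $\cW$ are taken to be finite on bounded sets. They converge when the integrals of all bounded continuous functions with bounded support converge.

\begin{theorem}\label{thm:all}
Almost surely there is a unique measure $\mu$ on $\cW$ whose image under $\gamma\mapsto(\gamma(0),\gamma(t))$ is $m_t$ for every rational $t>0$. It has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is carried by a Borel set on which $\gamma\mapsto\gamma(0)$ is injective.
\item For both models and every $\alpha\in\cV$, $\mu_N$ converges in law to $\mu$.
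\item There is a random path $\xi\in\cW$ with $\xi(0)=u(\xi)=0$ such that for all measurable $F\ge0$,
\begin{equation}\label{eq:palm}
\E\int F\,d\mu=2\iint\E F\big(t\mapsto x+ut+\xi(t)\big)\,dx\,du.
\end{equation}
\item For $a>0$, $a^{-2/3}\xi(a\,\cdot)$ has the law of $\xi$. For $t>0$, the law of $\xi(t)$ has no atoms.
\end{enumerate}
\end{theorem}

By (iv), $t^{2/3}$ is the exact order of the fluctuations in Theorem~\ref{thm:main}.

There are two related results for TASEP. Ferrari, Martin and Pimentel \cite{FMP09} bound the fluctuations in a fan from above by those of last passage geodesics. Rahman and Vir\'ag \cite{RV21} show that, for initial conditions that vary on the KPZ scale, the second-class particle converges to a competition interface of $\cL$. A fan falls outside their setting. Its initial profile collapses to a single narrow wedge, and the particle lies in a given window of width $N^{2/3}$ only with probability of order $N^{-1/3}$. For the same reason, convergence of the height function to $\cL$, proved by Aggarwal, Corwin and Hegde \cite{ACH24}, does not by itself say anything about one particle.

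The proof has four steps. First, the labeling process of \cite{DH24,DH26} shows that certain height differences, evaluated at the particle, are almost monotone in time. This forces the trajectory to be straight up to an error $t^{2/3}$. Second, about $N^{1/3}$ out of $N^{2/3}$ consecutive particles travel in a given window, and the height function counts them. Averaging over starting points in this way is a KPZ-scale version of the argument of \cite{FK95}. We show that $m_t$ is carried by a graph, so that these counts determine whole trajectories. Third, the Hecke algebra and Martin's queue \cite{Mar20} show that the limit forgets the early history of the particle. Finally, inside the fan the process depends on only finitely many sites of the initial condition.

\subsection{Organization of the paper}
Section~\ref{sec:main} reduces parts (ii) and (iii) of Theorem~\ref{thm:main} to two technical theorems. Section~\ref{sec:straight} proves the bounds on trajectories, and Section~\ref{sec:measure} proves Theorem~\ref{thm:all}. Section~\ref{sec:convoy} proves the limit theorem for the packed process. Section~\ref{sec:general} treats general initial conditions and proves Theorem~\ref{thm:main}(i).

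\section{Proof of the main theorem}\label{sec:main}
A configuration $\zeta$ is \emph{step-like} if $\st_a\le\zeta\le\st_b$ for some $a\le b$. As in \cite{AAV11}, particles of the packed process with equal speeds form a \emph{convoy}. We say that a trajectory $Y$ \emph{follows the convoy of $i$} if, for some $n$,
\[
Y(t)\in\{X_k(t):|k|\le n,\ U_k=U_i\}\quad\text{for all large integers }t.
\]

\begin{lemma}\label{lem:sandwich}
If $\st_a\le\zeta\le\zeta'\le\st_b$, then all discrepancies between $\zeta_t$ and $\zeta'_t$ lie in $\{X_i(t):a<i\le b\}$. If there is only one discrepancy, then almost surely it follows the convoy of some $i\in(a,b]$.
\end{lemma}
\begin{proof}
The given set consists of the discrepancies between the evolutions of $\st_a$ and $\st_b$, so the first claim follows from (P1). Particles with different speeds separate linearly. By (P2), the jump of the discrepancy at time $t$ is $O(\log t)$ almost surely, so eventually it cannot pass between such particles.
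\end{proof}

\begin{theorem}\label{thm:packed}
The packed process has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every compact $K\subset\cV$ there are $c,C>0$ such that for all $N,r\ge1$,
\[
\Pb\Big(U_0\in K,\ \max_{t\le N}|X_0(t)-U_0t|>rN^{2/3}\Big)\le Ce^{-r^c}.
\]
\item For every $k$, $\one_{U_k=U_0}\|\xi_N^{X_k}-\xi_N^{X_0}\|\to0$ in probability.
\item For every event $\mathsf E$ and every bounded continuous $f$ on $\cW$, $\E[f(\xi_N^{X_0});\mathsf E]\to\Pb(\mathsf E)\,\E f(\xi)$.
\end{enumerate}
\end{theorem}

For a configuration $\eta$, let $\eta^{(k)}$ be the step-like configuration that equals $1$ on $(-\infty,-k]$, equals $\eta$ on $(-k,k)$, and equals $0$ on $[k,\infty)$.

\begin{theorem}\label{thm:finite}
Let $\eta$ have densities $\rho_->\rho_+$ and let $v_-<v<v'<v_+$. Almost surely, for all large $k$,
\[
\eta_t(y)=\eta_t^{(k)}(y)\quad\text{for all $t\ge0$ and all }vt<y\le v't.
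\]
If $\eta$ vanishes far to the right, the restriction $y\le v't$ can be dropped. If it equals $1$ far to the left, the restriction $y>vt$ can be dropped.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
Apply Theorem~\ref{thm:finite} to $\eta$ and to $\eta+\one_{\{0\}}$, for all rational $v<v'$ in the fan. Suppose that $X(t)/t$ has a limit point $U\in(v,v')$. For large $k$, the second-class particle $X^{(k)}$ added at the origin to $\eta^{(k)}$ coincides with $X$ whenever either of them is in the cone $vt<y\le v't$. By Lemma~\ref{lem:sandwich}, $X^{(k)}$ has a speed, which must then be $U$. So $X^{(k)}$ eventually stays in the cone, and $X=X^{(k)}$ from then on.

Thus, almost surely on $\mathsf I$, $X$ follows the convoy of a random index $J$. Part (ii) now follows from Theorem~\ref{thm:packed}(a) and the Borel--Cantelli lemma, with $N=2^n$ and $r=(2\log n)^{1/c}$. By Theorem~\ref{thm:packed}(b), $\|\xi_N^X-\xi_N^{X_J}\|\to0$ in probability on $\mathsf I$. By Theorem~\ref{thm:packed}(c) and translation invariance,
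\[
\E\big[f(\xi_N^{X_J});\mathsf E\big]=\sum_{i\in\Z}\E\big[f(\xi_N^{X_i});\mathsf E\cap\{J=i\}\big]\longrightarrow\Pb(\mathsf E)\,\E f(\xi).\qedhere
\]
\end{proof}

\section{Straightness of trajectories}\label{sec:straight}
In this section $K\subset\cV$ is a compact interval, $N$ is large, and $L=N^{2/3}$. The constants $c,C>0$ depend on the model and on $K$, and may change from line to line. An event is \emph{overwhelming} in $N$ if it has probability at least $1-Ce^{-N^c}$. By (P2), any second-class particle $Y$ satisfies
\begin{equation}\label{eq:jump}
|Y(t+1)-Y(t)|\le(N+t)^{1/100}\quad\text{for all }t\ge0
\end{equation}
with overwhelming probability.

The height function of the packed process and its limit shape are
\[
H(x;y,t)=\#\{i\le x:X_i(t)>y\},\qquad G(y,t)=\max_{0\le\rho\le1}\big(tj(\rho)-\rho y\big).
\]
For $y/t\in\cV$ we have $\partial_yG(y,t)=-\varrho(y/t)$, and $-\varrho'$ is bounded above and below by positive constants. We will often use the identity
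\begin{equation}\label{eq:count}
\#\{x<i\le x':y<X_i(t)\le y'\}=H(x';y,t)-H(x;y,t)-H(x';y',t)+H(x;y',t).
\end{equation}

\subsection{Labeling processes}
The following bound is a crude form of the geometric domination in \cite{BS10,DH24} and \cite[Section 4.3]{DH26}. We include its short proof.

\begin{lemma}\label{lem:label}
Consider a multi-class process with a tagged particle $Y$, alone in its class, and a group consisting of all particles in an interval of classes adjacent to that of $Y$. Let $D(t)$ be the number of group members to the right of $Y(t)$ if the group has lower priority than $Y$, and to the left of $Y(t)$ if it has higher priority. If $D(s)<\infty$, then for $t\ge s$ and $k\ge1$,
\[
\Pb\big(D(t)\ge D(s)+k\mid\cF_s\big)\le\frac{q^k}{1-q}.
\]
\end{lemma}
\begin{proof}
By truncation and (P2), we may assume that the group is finite. Merge $Y$ and the group into one class, and condition on the merged process. Number the particles of the merged class $0,1,2,\dots$ in spatial order, starting from the side counted by $D$. Then $Y$ has number $D(t)$.

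The coins or clocks used when two of these particles meet do not affect the merged process. So, under the conditioning, $D$ is a Markov chain with censored transitions. In the six-vertex model, at each vertex where the particles $d$ and $d+1$ meet, it moves from $d$ to $d+1$ with probability $b_1$ and from $d+1$ to $d$ with probability $b_2$. In ASEP it makes these moves at rates $q$ and $1$ while the two particles are adjacent.

If $q=0$, then $D$ cannot increase. Otherwise every transition preserves the measure $d\mapsto q^{d-D(s)}$. This measure bounds the law of $D(s)$ pointwise, hence also the law of $D(t)$. Now sum over $d\ge D(s)+k$.
\end{proof}

For $b\in\Z$ let
\[
\Delta_b(t)=H(b;X_0(t),t)-H(0;X_0(t),t).
\]
Take $Y=X_0$ in Lemma~\ref{lem:label}. For $b>0$ and the group $(0,b]$ we have $D=\Delta_b$. For $b<0$ and the group $(b,0)$ we have $D=\Delta_b+|b|-1$. By a union bound, with overwhelming probability,
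\begin{equation}\label{eq:rule}
\Delta_b(t)\le\Delta_b(s)+N^{1/3}\quad\text{for all }|b|\le N\text{ and }0\le s\le t\le2N.
\end{equation}

\subsection{Uniform bounds on the height function}
We use a weak form of the known one-point tail bounds. They are stated in \cite[Section 1.3]{DH24} for the six-vertex model, and in \cite[Section 3 and its appendices]{ACG23} for ASEP.

\begin{proposition}[\cite{ACG23,DH24}]\label{prop:onepoint}
For $t,r\ge1$ and $y/t\in K$,
\[
\Pb\big(|H(0;y,t)-G(y,t)|>rt^{1/3}\big)\le Ce^{-r^c}.
\]
\end{proposition}

For $v\in K$ and $a\ge1$ define
\[
R(v,a)=1+N^{-1/3}\max\big\{|H(x;y,t)-G(y-x,t)|:|x|\le aL,\ N\le t\le2N,\ |y-vt|\le aL\big\}.
\]

\begin{proposition}\label{prop:box}
For $v\in K$, $1\le a\le3N^{1/4}$ and $r\ge1$, we have $\Pb(R(v,a)>r)\le Ca^2e^{-r^c}$.
\end{proposition}
\begin{proof}
We use subadditivity as in \cite{Ros81} and chaining as in \cite{BSS14}. The region is covered by $O(a^2)$ translates of regions with $a=1$, whose directions lie in a slightly larger compact interval. So we may take $a=1$.

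Extend the coins or clocks to negative times. For $p=(x,s)$ and $p'=(y,t)$ with $s\le t$, start $\st_x$ at time $s$, and let $H(p;p')$ be the number of particles to the right of $y$ at time $t$. If we delete these particles, what remains lies below $\st_y$. By (P1), $H(p;p'')\le H(p;p')+H(p';p'')$ for every later point $p''$. With $\rho=\varrho(v)$, the same inequality holds for
\[
\bar H(p;p')=H(p;p')-(t-s)j(\rho)+\rho(y-x).
\]
Call $(p,p')$ a \emph{link of scale $n$} if $n\le t-s\le200n$ and $|y-x-v(t-s)|\le200n^{2/3}$. If $n$ is at least a large constant $n_0$, the linear term subtracted in $\bar H$ differs from $G(y-x,t-s)$ by $O(n^{1/3})$. Proposition~\ref{prop:onepoint} then gives
\begin{equation}\label{eq:link}
\Pb\big(|\bar H(p;p')|>rn^{1/3}\big)\le Ce^{-r^c}.
\end{equation}

Let $p,p'$ lie in the tube $\{(x,s):-N\le s\le3N,\ |x-vs|\le2L\}$, with $t-s\ge N$. For each scale $n=2^mn_0\le N/16$, consider the grid of points $(\lfloor vkn+ln^{2/3}\rfloor,kn)$ with $k,l\in\Z$. Choose a grid point $p_n$ with time in $[s+2n,s+3n)$ whose transversal coordinate $x-vs$ is within $n^{2/3}$ of that of $p$. Choose $p_n'$ in the same way for $p'$, with time in $(t-3n,t-2n]$. If $n_1$ is the largest scale, then
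\[
p,\ p_{n_0},\ p_{2n_0},\ \dots,\ p_{n_1},\ p'_{n_1},\ \dots,\ p'_{n_0},\ p'
\]
is a chain with at most four links of each scale. As $p$ and $p'$ vary, at most $C(N/n)^{5/3}$ links of scale $n$ occur. By \eqref{eq:link}, outside an event of probability $Ce^{-r^c}$ every such link has $\bar H\le r(N/n)^{1/6}n^{1/3}$. Summing along the chain gives $\bar H(p;p')\le CrN^{1/3}$ for all such $p,p'$.

For the lower bound, fix points $o,o'$ on the axis of the tube at times $-N$ and $3N$. If $p$ has time $0$ and $p'$ has time in $[N,2N]$, then
\[
\bar H(p;p')\ge\bar H(o;o')-\bar H(o;p)-\bar H(p';o').
\]
Apply \eqref{eq:link} to the first term and the uniform upper bound to the other two.
\end{proof}

The next lemma says that this bound survives conditioning on the rare event that $X_0$ visits the region.

\begin{lemma}\label{lem:bias}
For $v\in K$, $1\le a\le N^{1/4}$, $r\ge1$ and any integer $t_0\in[N,2N]$,
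\[
\Pb\big(|X_0(t_0)-vt_0|\le aL,\ R(v,a)>r\big)\le CN^{-1/3}a^3e^{-r^c}.
\]
\end{lemma}
\begin{proof}
Write $R'=R(v,a+2)$. For $1\le i\le L$, the translate of this event by $i$ has the same probability. It implies that $R'>r$ and $|X_i(t_0)-vt_0|\le(a+1)L$. By \eqref{eq:count}, the number of $i$ with the second property is at most $CaL^2/N+4N^{1/3}R'\le CaN^{1/3}R'$. So $\lfloor L\rfloor$ times the probability is at most $CaN^{1/3}\E[R';R'>r]$, and Proposition~\ref{prop:box} applies.
\end{proof}

\subsection{Bounds on one time scale}
A trajectory can bend only where the height function is far from its limit shape.

\begin{lemma}\label{lem:bend}
Assume \eqref{eq:rule}, and let $v\in K$ and $1\le a\le N^{1/4}$. Let $N\le s<t\le2N$ satisfy $|X_0(s)-vs|\le aL$ and $|X_0(t)-vt|\le aL$, and put $d=X_0(s)-\frac stX_0(t)$. For every integer $1\le b\le aL$ with $b(t-s)\le|d|N$,
\[
b\,|d|\le CN^{4/3}R(v,a).
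\]
\end{lemma}
\begin{proof}
Write $y=X_0(s)$ and $z=X_0(t)$, and suppose that $d>0$. Replacing $H$ by $G$ in \eqref{eq:rule} gives
\begin{align*}
4N^{1/3}R(v,a)&\ge G(z-b,t)-G(z,t)-G(y-b,s)+G(y,s)\\
&=\int_0^b\Big[\varrho\Big(\frac{z-w}t\Big)-\varrho\Big(\frac{y-w}s\Big)\Big]dw.
\end{align*}
For $0\le w\le b$, the assumption on $b$ gives
\[
\frac{y-w}s-\frac{z-w}t=\frac ds-\frac{w(t-s)}{st}\ge\frac ds\Big(1-\frac wb\Big).
\]
So the integral is at least $cbd/N$. If $d<0$, use $\Delta_{-b}$ in place of $\Delta_b$.
\end{proof}

Let $V(t)=X_0(t)/t$, and write $\osc$ for the maximum minus the minimum.

\begin{proposition}\label{prop:block}
Let $I\subset K$ be an interval of length $|I|\ge N^{-1/3}$. For $1\le r\le N^{1/4}$ and any integer $t_0\in[N,2N]$,
\[
\Pb\Big(V(t_0)\in I,\ \osc_{[N,2N]}V>rN^{-1/3}\Big)\le C|I|e^{-r^c}.
\]
\end{proposition}
\begin{proof}
The event $V(t_0)\in I$ is covered by $O(|I|N^{1/3})$ events of the form $|X_0(t_0)-vt_0|\le L$ with $v\in K$. Each has probability at most $CN^{-1/3}$, by the count in the proof of Lemma~\ref{lem:bias}. So we may assume $r\ge8$. We may also assume \eqref{eq:jump} and \eqref{eq:rule}.

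If the oscillation exceeds $rN^{-1/3}$, then $|X_0(s)-vs|>rL/2$ for some $s\in[N,2N]$. Take such an $s$ closest to $t_0$. Then $|X_0(s)-vs|\le rL$ by \eqref{eq:jump}, and $|V(s)-V(t_0)|\ge rL/(8N)$. Apply Lemma~\ref{lem:bend} to the times $s$ and $t_0$, taken in increasing order, with $a=r$ and $b=\lfloor L\rfloor$. Since $|d|\ge rL/8$, we get $R(v,r)\ge cr$. By Lemma~\ref{lem:bias} this has probability at most $CN^{-1/3}e^{-r^c}$.
\end{proof}

\subsection{Summing over time scales}

\begin{corollary}\label{cor:straight}
With overwhelming probability, $|V(t)-U_0|\le N^{-1/5}$ for all $t\ge N$ such that $V(t)\in K$.
\end{corollary}
\begin{proof}
Let $K'\subset\cV$ be a compact interval with $K$ in its interior. Apply Proposition~\ref{prop:block} on each block $[M,2M]$ with $M=2^nN$, taking $I=K'$, $r=M^{1/12}$ and all $t_0$. With overwhelming probability, $V$ oscillates by at most $M^{-1/4}$ on every block where it visits $K'$. These bounds sum to $CN^{-1/4}$. Starting from a block where $V$ visits $K$, induction shows that it visits $K'$ on every later block.
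\end{proof}

Put $\psi(s)=s^{1/4}+s^{5/6}$ and
\[
\Theta_N=\sup_{t>0}\frac{|X_0(t)-U_0t|}{L\,\psi(t/N)}.
\]
Since $\psi$ is concave, the supremum may be taken over integers.

\begin{proposition}\label{prop:scales}
Let $N$ be an integer and let $I\subset K$ be an interval with $|I|\ge N^{-1/3}$. For $1\le r\le N^{1/24}$,
\[
\Pb\big(\{V(N)\in I\text{ or }U_0\in I\}\cap\{\Theta_N>Cr\}\big)\le C|I|e^{-r^c}.
\]
\end{proposition}
\begin{proof}
Let $M$ range over the powers of two that are at least $\sqrt N$, and let $M_0$ be the one with $M_0\le N<2M_0$. Put
\[
r_M=r\max(M/N,N/M)^{1/6}\le M^{1/4},\qquad\varepsilon_M=r_MM^{-1/3}.
\]
Then $\varepsilon_{2M}\le2^{-1/6}\varepsilon_M$. Let $I_M$ be the neighborhood of $I$ of radius $\sum_{M'\ge\min(M,M_0)}\varepsilon_{M'}$. This radius is at most $CN^{-1/24}$, and $M^{-1/3}\le|I_M|\le C|I|r_M^3$.

Call the block $[M,2M]$ \emph{bad} if $V$ oscillates by more than $\varepsilon_M$ on it, and $V(t_0)\in I_M$ for some $t_0\in\{M,2M,N\}\cap[M,2M]$. By Proposition~\ref{prop:block}, the probability that some block is bad is at most
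\[
C|I|\sum_Mr_M^3e^{-r_M^c}\le C|I|e^{-r^c}.
\]

Suppose that no block is bad. If $V(N)\in I$, induction in both directions from $M_0$ shows that every block has oscillation at most $\varepsilon_M$. If $U_0\in I$, the same follows by downward induction from any $M$ so large that $|V(2M)-U_0|\le\varepsilon_{M_0}$. In both cases, for $t\in[M,2M]$,
\[
|X_0(t)-U_0t|\le CM\varepsilon_M\le CrL\,\psi(t/N).
\]
For $t\le2\sqrt N$, \eqref{eq:jump} gives $|X_0(t)-U_0t|\le CtN^{1/100}\le L\,\psi(t/N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packed}(a)]
For $r\le N^{1/24}$, apply Proposition~\ref{prop:scales} with $I=K$. By monotonicity in $r$, this covers $r\le N$ after decreasing $c$. For large $r>N$, the event requires a jump of size $cr^{2/3}$ among the first $N$ steps, and (P2) applies.
\end{proof}

\section{The limit of all trajectories}\label{sec:measure}
\subsection{The directed landscape}
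We recall some facts from \cite{DOV22}. The function $\cL$ is continuous, and its restrictions to disjoint time intervals are independent. For $0<s<t$,
\begin{equation}\label{eq:compose}
\cL(x,0;z,t)=\max_w\big[\cL(x,0;w,s)+\cL(w,s;z,t)\big],
\end{equation}
and the maximizers stay bounded when $x$ and $z$ do. The law of $\cL$ is invariant under translations, under the shears $\cL(x+as,s;y+at,t)+2a(y-x)+a^2(t-s)$, and under the rescalings $a\cL(a^{-2}x,a^{-3}s;a^{-2}y,a^{-3}t)$ with $a>0$. For fixed $t$, the function $\cL(-y,0;-x,t)$ of $(x,y)$ has the same law as $\cL(x,0;y,t)$.

We need two further results. The first is contained in \cite[Theorems 2.12 and 2.23]{ACH24}, where the six-vertex model is written with particles and holes exchanged.

\begin{proposition}[\cite{ACH24}]\label{prop:ACH}
Fix $\alpha\in\cV$ and put $\rho=\varrho(\alpha)$, $\beta=\beta(\alpha)$, $\sigma=\sigma(\alpha)$ and $L=N^{2/3}$. With arguments rounded to integers, the functions
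\[
\cL_N(x;y,t)=\frac{Nt\,j(\rho)-\rho\big(\alpha Nt+\beta L(y-x)\big)-H(\beta Lx;\alpha Nt+\beta Ly,Nt)}{\sigma N^{1/3}}
\]
converge in law to $\cL(x,0;y,t)$, locally uniformly in $(x,y)$ and jointly for any finite set of times $t>0$.
\end{proposition}

Let $B_1,B_2,B_3$ be independent Brownian motions of variance $2$ started at $0$. Let $\Lambda_i(y)$ be the last passage value from $(0,i)$ to $(y,1)$ across them. Explicitly, put $W_i=B_{i+1}-B_i$ and $M_i(y)=\max_{[0,y]}W_i$ for $i=1,2$. Then
\begin{equation}\label{eq:LPP}
\Lambda_1=B_1,\qquad\Lambda_2=B_1+M_1,\qquad\Lambda_3(y)=B_1(y)+\max_{[0,y]}(W_1+M_2).
\end{equation}

\begin{proposition}[Theorem 1.1 in \cite{Dau21}]\label{prop:Dau}
Fix $s<t$, $x_1<x_2<x_3$ and $b>0$. The joint law of the increments of $\cL(x_i,s;\,\cdot\,,t)$ on $[-b,b]$, for $i=1,2,3$, is absolutely continuous with respect to that of the increments of $\Lambda_i(\,\cdot+b+1)$.
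\end{proposition}

\begin{lemma}\label{lem:graph}
For each $t>0$, almost surely $m_t$ is carried by the graph $\{y=\Phi_t(x)\}$ of a Borel function.
\end{lemma}
\begin{proof}
We first show that the Stieltjes measures of the continuous nondecreasing functions $M_1=\Lambda_2-\Lambda_1$ and $A=\Lambda_3-\Lambda_2$ are mutually singular. Let $Z_i$ be the closed set $\{W_i=M_i\}$. By \eqref{eq:LPP}, $A=M_2$ on $Z_1$. On a component $J$ of the complement of $Z_2$, the function $M_2$ is constant, so $A$ is constant on the convex hull of $Z_1\cap J$. Hence $dA(Z_1\setminus Z_2)=0$.

The measure $dM_1$ is the image of Lebesgue measure under $a\mapsto\tau_a$, where $\tau_a\in Z_1$ is the time at which $W_1$ first hits $a>0$. If $\tau_a\in Z_2$, then $W_2+\frac12W_1$ is at its running maximum at time $\tau_a$. This Brownian motion is independent of $W_1$, so that event has probability zero. By Fubini's theorem, $dM_1$ is carried by $Z_1\setminus Z_2$. This proves the singularity.

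By Proposition~\ref{prop:Dau}, the measures $m_t((x_1,x_2]\times\cdot)$ and $m_t((x_2,x_3]\times\cdot)$ are almost surely singular. By the symmetry of $\cL$ we may exchange the two coordinates. Taking countable unions, we find for each rational $y$ a Borel set $S_y$ that carries $m_t(\cdot\times(-\infty,y])$ and is null for $m_t(\cdot\times(y,\infty))$. For $m_t$-almost every $(x,z)$ and all rational $y$, we then have $x\in S_y$ exactly when $z\le y$. Take $\Phi_t(x)=\inf\{y\in\mathbb Q:x\in S_y\}$.
\end{proof}

\subsection{Tightness}
Fix $\alpha\in\cV$ and write $\beta=\beta(\alpha)$ and $\sigma=\sigma(\alpha)$. For $0<t<\infty$ and $A>0$, let
\[
\cW_{t,A}=\{\gamma:|\gamma(0)|\le A,\ |\gamma(t)|\le A\},\qquad\cW_{\infty,A}=\{\gamma:|\gamma(0)|\le A,\ |u(\gamma)|\le A\}.
\]
We write $\hat\gamma(s)=\gamma(s)-\gamma(0)-u(\gamma)s$.

\begin{lemma}\label{lem:tight}
For $t\in(0,\infty]$ and $A>0$, the restrictions of the measures $\E\mu_N$ to $\cW_{t,A}$ have bounded mass and are tight. For each $r$, the variables $\mu_N(\|\gamma\|\le r)$ are bounded in $L^2$.
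\end{lemma}
\begin{proof}
The last claim follows from \eqref{eq:count} at time $N$ and Proposition~\ref{prop:box}. For the first, only $O(L)$ indices have $|\gamma_i(0)|\le A$, and each $\gamma_i-\gamma_i(0)$ has the law of $\gamma_0$. So it suffices to consider the measures $N^{1/3}\Pb(\gamma_0\in\cdot\cap\cW_{t,2A})$. We may assume \eqref{eq:jump} and \eqref{eq:rule}.

If $\gamma_0\in\cW_{t,2A}$, then $V(\lfloor Nt\rfloor)$, or $U_0$ when $t=\infty$, lies in an interval of length $CN^{-1/3}$. By Proposition~\ref{prop:scales}, for large $N$ and outside a set of mass $Ce^{-r^c}$,
\begin{equation}\label{eq:envelope}
|\hat\gamma_0(s)|\le Cr\psi(s)\text{ for all }s\ge0,\qquad\text{and hence}\quad|u(\gamma_0)|\le Cr.
\end{equation}
Since $U_0$ has a bounded density, the total mass is bounded. The bounds \eqref{eq:envelope} also control the path near $s=0$ and $s=\infty$. By the Arzel\`a--Ascoli theorem, it remains to control the modulus of continuity on each interval $[2^m,2^{m+1}]$. Replacing $N$ by $2^mN$, we may take $m=0$.

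Fix $\varepsilon>0$. By \eqref{eq:envelope}, for large $a$ we may assume that $|X_0(s)-\alpha s|\le aL$ on $[N,2N]$. Suppose that $N\le s<s'\le2N$ satisfy
\[
s'-s\le\frac{\varepsilon N}{2a},\qquad|X_0(s')-X_0(s)-\alpha(s'-s)|\ge\varepsilon L.
\]
Then Lemma~\ref{lem:bend} applies with $|d|\ge\varepsilon L/2$ and $b=\lfloor aL\rfloor$, and gives $R(\alpha,a)\ge ca\varepsilon$. By Lemma~\ref{lem:bias}, such paths have mass at most $Ca^3e^{-(ca\varepsilon)^c}$. This tends to $0$ as $a\to\infty$.
\end{proof}

\begin{remark}\label{rem:L1}
By Lemma~\ref{lem:tight}, the random measures $\mu_N$ are tight, see \cite[Chapter 4]{Kal17}. Suppose that $\mu_N\to\mu$ almost surely along a subsequence, after a Skorokhod representation. Let $F$ be bounded, vanish outside some $\cW_{t,A}$, and be continuous off a null set of $\E\mu$. Then $\int F\,d\mu_N\to\int F\,d\mu$ in $L^1$. Indeed, by the lemma, cutting $F$ off outside a large ball causes a uniformly small error in $L^1$, and the truncated integrals are uniformly integrable. The same reasoning applies to random measures bounded by $\mu_N$.
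\end{remark}

\subsection{Proof of Theorem~\ref{thm:all}}
Let $(\mu,\cL)$ be a subsequential limit in law of $\mu_N$ together with the functions $\cL_N(\cdot\,;\cdot,t)$, for rational $t>0$. By \eqref{eq:count}, the image of $\mu_N$ under $\gamma\mapsto(\gamma(0),\gamma(t))$ is, up to rounding, the measure defined from $\cL_N$ as $m_t$ is defined from $\cL$. By Proposition~\ref{prop:ACH} and Remark~\ref{rem:L1}, the corresponding image of $\mu$ is $m_t$. This proves existence.

By Lemma~\ref{lem:graph}, every measure with these images is carried by the Borel set
\[
\Gamma=\{\gamma\in\cW:\gamma(t)=\Phi_t(\gamma(0))\text{ for all rational }t>0\},
\]
on which $\gamma\mapsto\gamma(0)$ is injective. An injective Borel map between standard Borel spaces is an isomorphism onto its image. So a measure carried by $\Gamma$ is determined by its image under $\gamma\mapsto(\gamma(0),\gamma(1))$. This proves uniqueness and (i). It also shows that the conditional law of $\mu$ given $\cL$ is a point mass that does not depend on the subsequence, which proves (ii).

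By \eqref{eq:constants} we have $\beta^2|\varrho'(\alpha)|=2\sigma$. Proposition~\ref{prop:speed} and Remark~\ref{rem:L1} then show that the image of $\E\mu$ under $\gamma\mapsto(\gamma(0),u(\gamma))$ is $2\,dx\,du$. By uniqueness, translating or shearing $\cL$ adds the same affine function to every path of $\mu$. So $\E\mu$ is invariant under adding affine functions. In the coordinates $(\gamma(0),u(\gamma),\hat\gamma)$ it is therefore the product of $2\,dx\,du$ and a probability measure. This is (iii). In the same way, the scale invariance of $\cL$ gives the first claim of (iv).

It remains to exclude atoms. Fix integers $0<s<t$. Call $z$ \emph{regular} if, for every integer $A\ge1$, the function $\cL(A,s;\,\cdot\,,t)-\cL(-A,s;\,\cdot\,,t)$ is constant near $z$. The function $M_1$ is almost surely constant near any fixed positive time. So by Proposition~\ref{prop:Dau}, each fixed $z$ is almost surely regular.

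Let $z$ be regular. Since the mixed differences of $\cL$ are nonnegative, for $|w|\le A$ and $z'$ near $z$ the value $\cL(w,s;z',t)$ is a function of $w$ plus a function of $z'$. By \eqref{eq:compose}, $m_t$ then vanishes near $(x,z)$ for every $x$. Hence, for $\mu$-almost every $\gamma$, the point $\gamma(t)$ is not regular. For $a\in\R$ it follows that
\[
\mu\Big(\hat\gamma(t)-\frac ts\hat\gamma(s)=a\Big)\le m_s\Big\{(x,y):x+\frac ts(y-x)+a\text{ is not regular}\Big\}.
\]
The right side has mean zero, because $m_s$ is independent of the set of regular points. Thus $\xi(t)-\frac ts\xi(s)$ has no atoms. The events $\{\xi(n)=an^{2/3}\}$, $n\ge1$, are therefore pairwise disjoint up to null sets. They have equal probabilities by self-similarity, so they are null. \qed

\section{Convoys}\label{sec:convoy}
In this section we prove parts (b) and (c) of Theorem~\ref{thm:packed}. We pass from a fixed direction to a random one by averaging.

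\begin{lemma}\label{lem:average}
Let $U\in\cV$ have a bounded density, and let $Z_N$ be uniformly bounded random variables. If $N^{1/3}\E[Z_N;\alpha\le U\le\alpha+N^{-1/3}]\to0$ for every $\alpha\in\cV$, then $\E Z_N\to0$.
\end{lemma}
\begin{proof}
The integral of this expression over $\alpha\in\R$ is $\E Z_N$. Apply bounded convergence.
\end{proof}

We write $\mathcal B=\{\gamma:0\le\gamma(0)\le1,\ 0\le u(\gamma)\le1/\beta\}$. The second condition holds for $\gamma_i$ exactly when $\alpha\le U_i\le\alpha+N^{-1/3}$. By \eqref{eq:palm}, the boundary of $\mathcal B$ is null for $\E\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:packed}(b)]
Fix $\alpha$ and consider the measure
\[
\nu_N=\frac1{\sigma N^{1/3}}\sum_i\one_{U_i=U_{i+k}}\one_{\gamma_i\in\mathcal B}\,\delta_{(\gamma_i,\gamma_{i+k})}
\]
on $\cW^2$. Both of its marginals are bounded by the restriction of $\mu_N$ to a fixed set $\cW_{\infty,A}$. So $\nu_N$ is tight, and its total mass is uniformly integrable. In any joint subsequential limit $(\mu,\nu)$, both marginals of $\nu$ are bounded by $\mu$, and $\nu$-almost every pair has $\gamma(0)=\gamma'(0)$. By Theorem~\ref{thm:all}(i), $\nu$ is carried by the diagonal. Hence $\E\int1\wedge(\beta\|\gamma-\gamma'\|)\,d\nu_N\to0$. By translation invariance, this is the hypothesis of Lemma~\ref{lem:average} for $U=U_0$ and
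\[
Z_N=\one_{U_0=U_k}\big(1\wedge N^{-2/3}\|X_k(N\,\cdot)-X_0(N\,\cdot)\|\big).\qedhere
\]
\end{proof}

\subsection{Hecke algebra and queues}
Let $Y$ be a second-class particle in a step-like configuration $\zeta$. After a translation, there is an $\ell$ with $\st_0\le\zeta\le\zeta+\one_{\{Y(0)\}}\le\st_\ell$. For $n\in\Z$, let $Y_n$ be the second-class particle obtained by translating this initial condition by $n\ell$. By Lemma~\ref{lem:sandwich}, $Y_n$ follows the convoy of an index in the block $\mathsf B_n=(n\ell,(n+1)\ell]$. Let $J_n$ be the smallest such index. We will show that the indices $J_n$ make up the same fraction of every convoy.

Permute the initial positions of the classes within each block $\mathsf B_n$, in the same way for all $n$. Put the smallest classes on the particles of the translate of $\zeta$, the next class on $Y_n(0)$, and the other classes on the holes. Let $X_i'(t)$ be the trajectories of this permuted process. Then $Y_n=X'_{n\ell+i_0}$ for a fixed $i_0$, and $\{X_i'(t):i\in\mathsf B_n\}=\{X_i(t):i\in\mathsf B_n\}$.

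Given a sequence $(z_i)$, the \emph{move at $i$} exchanges $z_i$ and $z_{i+1}$ with probability $1$ if $z_i<z_{i+1}$, and with probability $q$ otherwise. The next lemma is an instance of color-position symmetry \cite{BB21,Buf20}.

\begin{lemma}\label{lem:hecke}
For each $t$, the sequence $(X_i'(t))_i$ has the law obtained from $(X_i(t))_i$ by applying, independently in each block, a fixed finite list of moves that does not depend on $t$.
\end{lemma}
\begin{proof}
In the shifted frame of \cite{DH26}, each vertex of the six-vertex model is a random adjacent transposition, as is each clock ring of ASEP. By (P2), we may censor all updates outside a large finite union of blocks.

Identify laws on permutations with elements of the Hecke algebra with relation $(T-1)(T+q)=0$, as in \cite{Buf20}. Left multiplication by a generator is the move acting on two adjacent sites, and right multiplication is the move acting on two adjacent classes. The evolution up to time $t$ is left multiplication by an element $h$, which is also the law of the packed process at time $t$. If $w$ is the initial permutation, the law of the permuted process is $hT_w$. Write $T_w$ as a product of generators along a reduced word in each block, and let these act on $h$ from the right.
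\end{proof}

Let $I=(v,v']$ with $v<v'$ in $\cV$, and put $\lambda=\varrho(v')<\lambda'=\varrho(v)$. Define a word $\omega$ by calling the site $i$ \emph{slow}, \emph{middle} or \emph{fast} according to whether $U_i\le v$, $U_i\in I$ or $U_i>v'$. For both models, up to a reflection of $\Z$, this word has the translation-ergodic stationary law of two-class ASEP \cite{AAV11,ACG23,DH24}. Martin described this law as follows.

\begin{proposition}[\cite{Mar20}]\label{prop:queue}
Consider a queue of length $Q\ge0$. At each site there is an arrival with probability $\lambda$ and, independently, a service with probability $\lambda'$. An arrival without a service increases $Q$ by one. A service without an arrival is \emph{unused} with probability $q^Q$, where $0^0=1$, and otherwise decreases $Q$ by one. In all other cases $Q$ is unchanged. Run the queue in stationarity. Mark sites with no service as slow, sites with an unused service as middle, and all others as fast. Up to reflection, this word has the law of $\omega$. In particular, the indicators $\one_{U_i>v}$ are independent Bernoulli variables with mean $\varrho(v)$.
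\end{proposition}

\begin{lemma}\label{lem:LLN}
For each $\alpha\in\cV$ there is a constant $\theta$ with the following property. For all $x<x'$ and $u<u'$, and with $I=\alpha+\beta N^{-1/3}(u,u']$,
\[
N^{-1/3}\sum_{x\beta L<n\ell\le x'\beta L}\Big(\one_{U_{J_n}\in I}-\theta\,\#\{i\in\mathsf B_n:U_i\in I\}\Big)\longrightarrow0\quad\text{in probability.}
\]
\end{lemma}
\begin{proof}
Let $Z_n=\one_{U_{J_n}\in I}$ and $S_n=\#\{i\in\mathsf B_n:U_i\in I\}$. Both are functions of the speeds of the permuted process. The moves commute with the monotone projection to three letters. Letting $t\to\infty$ in Lemma~\ref{lem:hecke}, we may therefore assume that, given $\omega$, the $Z_n$ are independent, with a law that depends only on the letters of $\omega$ in $\mathsf B_n$. Also $Z_n\le S_n$.

The same argument with two letters shows that $\Pb(U_{J_0}>v)=\Pi(\varrho(v))$ for a polynomial $\Pi$. Hence $\theta_N=\E Z_0/\E S_0$ converges to $\theta=\Pi'(\varrho(\alpha))/\ell$. The sum of $\E S_n$ over the given range is $O(N^{1/3})$. So it suffices to show that $\sum(Z_n-\theta_NS_n)$ is $O(N^{1/6})$ in probability.

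Call a boundary between blocks a \emph{renewal} if $Q=0$ there. We claim that, from any state, the expected number of unused services before the next renewal is bounded uniformly in $N$. Fix $z\in(q,1)$. When $Q=k$, the expected increment of $z^Q$ is
\[
z^k(1-z)\big[z^{-1}(1-q^k)\lambda'(1-\lambda)-\lambda(1-\lambda')\big].
\]
Since $\lambda<\lambda'$ both tend to $\varrho(\alpha)\in(0,1)$, this is at least $cq^k$ for all $k$ above a constant $k_0$. As $0\le z^Q\le1$, the expected number of unused services before $Q\le k_0$ is at most $1/c$. From any state $Q\le k_0$, a renewal occurs within $k_0+\ell$ steps with probability bounded below. This proves the claim. By the strong Markov property, the number in question then has uniformly exponential tails.

The queue is positive recurrent, and $Z_n-\theta_NS_n$ has mean zero in stationarity. So its sums between successive renewals are independent, identically distributed and centered. Each is bounded in absolute value by the number of unused services in its cycle, and thus has bounded variance. Each renewal is followed by an unused service with probability bounded below, so the expected number of renewals in the given range is $O(N^{1/3})$. By Kolmogorov's maximal inequality, the complete cycles contribute $O(N^{1/6})$ in probability. By the exponential tails, so do the two incomplete ones.
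\end{proof}

\subsection{Proof of Theorem~\ref{thm:packed}(c)}
Keep the notation above, fix $\alpha$, and let
\[
\mu_N'=\frac1{\sigma N^{1/3}}\sum_n\delta_{\gamma_{J_n}}\le\mu_N.
\]
Let $(\mu,\mu')$ be a joint subsequential limit, so that $\mu'\le\mu$. By Lemma~\ref{lem:LLN} and Remark~\ref{rem:L1}, the measures $\mu'$ and $\theta\mu$ have the same image under $\gamma\mapsto(\gamma(0),u(\gamma))$. By Theorem~\ref{thm:all}(i), this map is injective on a Borel set that carries both. Hence $\mu'=\theta\mu$.

Let $f$ be bounded and Lipschitz on $\cW$, with $\E f(\xi)=0$. By \eqref{eq:palm} and Remark~\ref{rem:L1}, $\E\int_{\mathcal B}f(\hat\gamma)\,d\mu_N'\to0$. By invariance under translation by $\ell$, this says that
\[
N^{1/3}\,\E\big[f(\hat\gamma_{J_0});\ \alpha\le U_{J_0}\le\alpha+N^{-1/3}\big]\to0.
\]
On this event, $\xi_N^{X_{J_0}}=(1+O(N^{-1/3}))\hat\gamma_{J_0}$. By Lemma~\ref{lem:tight} we may thus replace $\hat\gamma_{J_0}$ by $\xi_N^{X_{J_0}}$. Lemma~\ref{lem:average} now shows that $\xi_N^{X_{J_0}}$ converges in law to $\xi$. Since $Y$ follows the convoy of $J_0$, part (b) gives
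\begin{equation}\label{eq:steplike}
\xi_N^Y\Longrightarrow\xi\quad\text{for every second-class particle $Y$ in a step-like configuration.}
\end{equation}

Given $\cF_T$, the trajectory $X_0(T+\cdot)$ is such a particle, and a fixed time shift is negligible after rescaling. So \eqref{eq:steplike} proves (c) for $\mathsf E\in\cF_T$. Every event can be approximated in probability by such events. \qed

\section{General initial conditions}\label{sec:general}
The arguments of this section use only (P1), (P2), Lemmas~\ref{lem:sandwich} and~\ref{lem:label}, Corollary~\ref{cor:straight}, and the independence in Proposition~\ref{prop:queue}. These statements keep their form when we exchange left with right and particles with holes. Each argument therefore has a mirror image.

\subsection{Distant sites do not affect the fan}

\begin{lemma}\label{lem:defect}
Let $v\in\cV$ and $\rho>\varrho(v)$. Suppose that $\st_{-k-1}\le\zeta\le\st_k$, that $\zeta(-k)=0$, and that $\zeta$ has at least $\rho k$ particles in $(-k,0]$. Let $Y$ be a second-class particle added at $-k$. With probability overwhelming in $k$, uniformly in $\zeta$, we have $Y(t)\le vt$ for all $t\ge0$.
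\end{lemma}
\begin{proof}
Choose $v''<v'<v$ in $\cV$ and $\varepsilon>0$ with $\varrho(v'')<\rho-2\varepsilon$. We first show that, with overwhelming probability,
\begin{equation}\label{eq:few}
\#\{-k\le i\le0:X_i(t)>v't\}\le(\rho-\varepsilon)k\quad\text{for all }t\ge0.
\end{equation}
For $t\le\sqrt k$ this follows from \eqref{eq:jump}. For $t\ge\sqrt k$, a particle counted in \eqref{eq:few} has $(X_i(t)-i)/t>v'$. By \eqref{eq:jump}, this ratio changes in small steps. If $U_i\le v''$, it would later visit $[(v'+v'')/2,v']$, which Corollary~\ref{cor:straight} excludes. So the count is at most $\#\{-k\le i\le0:U_i>v''\}$. This is a binomial variable with mean $(k+1)\varrho(v'')$, and \eqref{eq:few} follows.

Apply Lemma~\ref{lem:label} to $Y$ and the group $\zeta-\st_{-k-1}$. This group has higher priority than $Y$, and $D(0)=0$. At all times it contains the discrepancies between the evolutions of $\zeta\st_0$ and $\st_{-k-1}$, of which there are at least $\rho k$. By Lemma~\ref{lem:sandwich}, these lie in $\{X_i(t):-k\le i\le0\}$. By \eqref{eq:few}, at least $\varepsilon k$ of them lie at or to the left of $v't$. Hence $Y(t)>v't$ forces $D(t)\ge\varepsilon k$. A union bound shows that, with overwhelming probability, $Y(t)\le v't$ for all $t\le k^{10}$.

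For $t\ge k^{10}$, we use that $Y(t)\in\{X_i(t):|i|\le k\}$. By Corollary~\ref{cor:straight}, whenever $Y(t)/t\in[v',v]$ this ratio is within $2k^{-2}$ of one of the speeds $U_i$ with $|i|\le k$. By \eqref{eq:jump}, it changes by at most $k^{-2}$ per step. If it crossed $[v',v]$, this interval would be covered by $2k+1$ intervals of length $6k^{-2}$. This is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Pass from $\eta^{(k)}$ to $\eta^{(k+1)}$ in two steps. First remove the particle at $-k$ if $\eta(-k)=0$. Then add a particle at $k$ if $\eta(k)=1$. Fix $\rho\in(\varrho(v),\rho_-)$. For large $k$, Lemma~\ref{lem:defect} applies to the discrepancy created in the first step. Its mirror image, with $v'$ in place of $v$, applies to the one created in the second step.

By the Borel--Cantelli lemma, almost surely for all large $k$, the first discrepancy never enters $\{y>vt\}$ and the second never enters $\{y\le v't\}$. So in the cone, $\eta_t^{(k)}(y)$ does not depend on $k$ once $k$ is large. By (P2), it converges to $\eta_t(y)$. If $\eta$ vanishes far to the right, the second step is absent for large $k$, and similarly on the left.
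\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
We show that
\begin{equation}\label{eq:edge}
\lim_{v\uparrow v_+}\limsup_{t\to\infty}\Pb(X(t)>vt)=0.
\end{equation}
Together with its mirror image, this gives for each $\varepsilon>0$ a compact $K\subset(v_-,v_+)$ with $\Pb(X(t)/t\in K)\ge1-\varepsilon$ for large $t$. Then $X(t)/t\in K$ infinitely often with probability at least $1-\varepsilon$, and so $\Pb(\mathsf I)=1$.

Fix $v_0\in(v_-,v_+)$ and let $v_0\le v<v_+$. Suppose first that $\eta$ vanishes far to the right, so that $v_+=j'(0)$. By Theorem~\ref{thm:finite} and Lemma~\ref{lem:sandwich}, there is a random $n$ such that $X(t)>v_0t$ implies $X(t)\in\{X_i(t):|i|\le n\}$. These finitely many particles have speeds below $j'(0)$, and \eqref{eq:edge} follows.

Now suppose that $\eta$ has infinitely many particles to the right of the origin. Apply Lemma~\ref{lem:label} to $X$ and the group $\eta-\eta\st_0$. Since $D(0)=0$, the variables $D(t)$ are tight. By Theorem~\ref{thm:finite} for $\eta\st_0$, there is a random $n$ such that $(\eta\st_0)_t\ge(\st_{-n})_t$ on $\{y>v_0t\}$ for all $t$. For $w\ge1$, the discrepancies between $(\eta\st_w)_t$ and $(\eta\st_0)_t$ belong to the group. Those to the right of $vt$ lie in $\{X_i(t):-n<i\le w\}$. Hence, on the event $X(t)>vt$, for every $w_0$,
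\[
D(t)+n\ge\max_{w\le w_0}\sum_{i=1}^w\big(\eta(i)-\one_{X_i(t)>vt}\big).
\]
Let $t\to\infty$, then $v\uparrow v_+$, and then $w_0\to\infty$. The right side converges almost surely to
\[
\sup_{w\ge1}\sum_{i=1}^w\big(\eta(i)-\one_{U_i\ge v_+}\big),
\]
where the indicators are independent with mean $\rho_+$. If $\rho_+=0$, this supremum is infinite. If $\rho_+>0$, then by \eqref{eq:mild} and the central limit theorem, the sum exceeds $\sqrt w$ with probability bounded below along a subsequence. So the supremum is infinite with positive probability, and hence almost surely by Kolmogorov's zero-one law. As $D(t)+n$ is tight, \eqref{eq:edge} follows. \qed

\end{document}
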